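\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\de}{\partial}
\newcommand{\dv}{\operatorname{div}}

\title[Sharp regularity in the fully nonlinear thin obstacle problem]{The sharp modulus of continuity and $C^{1,1/2}$ estimates in the fully nonlinear thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal modulus of continuity of the gradient in the thin obstacle problem for every convex uniformly elliptic operator $F$, and for every uniformly elliptic $F$ in the plane. No homogeneity is assumed, and the constants depend only on dimension and ellipticity. We also obtain an expansion at regular points.

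We then show that solutions are $C^{1,1/2}$ for every convex $F$, which answers a question of Colombo, Fern\'andez-Real, and Ros-Oton. Finally, we prove that their $C^{1,\alpha_F}$ estimate holds under a Dini condition on $F$, and that this condition is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how regular the solutions of the fully nonlinear thin obstacle problem are when the operator has neither homogeneity nor symmetry. For the Laplacian the answer is $C^{1,1/2}$. For a convex $1$-homogeneous operator it is $C^{1,\alpha_F}$, with an exponent defined by a two-dimensional problem \cite{CFR24}. In general the answer is not a power, but we will see that it is still given by two-dimensional solutions, and that no convex operator is worse than the Laplacian.

\subsection{The setting}
We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $B_r^\pm=B_r\cap\{\pm x_n>0\}$. Given an obstacle $\varphi=\varphi(x')\in C^3$, we consider continuous viscosity solutions of
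\begin{equation}\label{eq.P}
\left\{\begin{array}{rcll}
F(D^2u)&=&0&\text{in }B_1\setminus Z,\\
F(D^2u)&\le&0&\text{in }B_1,\\
u&\ge&\varphi&\text{on }B_1\cap\{x_n=0\},
\end{array}\right.
\qquad Z:=\{x_n=0,\ u=\varphi\}.
\end{equation}
The free boundary is the boundary of the contact set $Z$ in the thin space $\{x_n=0\}$. Denoting by $\mathcal P^\pm$ the Pucci operators with constants $0<\lambda\le\Lambda$, we always assume that
\begin{equation}\label{eq.F}
\mathcal P^-(M-N)\le F(M)-F(N)\le\mathcal P^+(M-N),\qquad F(0)=0 .
\end{equation}
A constant is \emph{universal} if it depends only on $n$, $\lambda$, and $\Lambda$.

\subsection{Known results}
When $F$ is the Laplacian, solutions are $C^{1,\alpha}$ on each side of the obstacle \cite{Caf79}, and in fact $C^{1,1/2}$ \cite{AC04}. For convex $F$, estimates in $C^{1,\alpha}$ with a small $\alpha$ are due to Milakis and Silvestre \cite{MS08} in the symmetric case, and to Fern\'andez-Real \cite{Fer16} in general. Ros-Oton and Serra \cite{RS17} obtained $C^{1,1/2-\delta}$ estimates for $\Lambda/\lambda$ close to $1$, and proved that the free boundary is $C^1$ near regular points. Here a free boundary point, say $0$, is \emph{regular} if
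\begin{equation}\label{eq.regular}
\limsup_{r\downarrow0}\,r^{-\mu}\,\|u-\varphi-\de_nu(0)x_n\|_{L^\infty(B_r)}=\infty\quad\text{for some }\mu<2 .
\end{equation}

The strongest results we know of are those of Colombo, Fern\'andez-Real, and Ros-Oton \cite{CFR24}, for convex $F$ and $\varphi=0$. Let $F^*=\lim_{t\downarrow0}tF(\cdot/t)$ be the recession function, and let
\[
\omega_F(\tau):=\sup_{0<t\le\tau}\ \sup_{\|M\|\le1}|tF(M/t)-F^*(M)| .
\]
They showed that the blow-up at a regular point with normal $e\in\mathbb S^{n-2}$ is a two-dimensional solution for $F^*$, homogeneous of some degree $1+\alpha_F(e)$. With $\alpha_F:=\min_e\alpha_F(e)$, they proved the following.
\begin{itemize}
\item If $F$ is $1$-homogeneous, or more generally if $\omega_F$ decays like a power, then solutions are $C^{1,\alpha_F}$ and have an expansion at regular points. The constants depend on $F$. This is their main theorem.
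\item For general convex $F$, solutions are $C^{1,\alpha}$ for all $\alpha<\alpha_F$, but can fail to be $C^{1,\alpha_F}$.
\item If $F$ is rotationally invariant, then $\alpha_F\ge\frac12$ and solutions are $C^{1,1/2}$.
\end{itemize}
They left open whether $\alpha_F\ge\frac12$ without rotational invariance.

\subsection{Uniqueness of profiles}
Blowing up replaces $F$ by $F^*$ and forgets the intermediate scales. We work instead with global solutions for $F$ itself.

\begin{defi}
Let $G$ satisfy \eqref{eq.F} with $n=2$. A \emph{profile} of $G$ is a solution $U$ in all of $\R^2$ of the thin obstacle problem for $G$ with zero obstacle, whose contact set is $S:=\{x_2=0,\ x_1\le0\}$, and such that $\nabla U(0)=0$ and $\de_1U\ge0$.
\end{defi}

\begin{thm}\label{thm.profile}
Every such $G$ has exactly one profile $U$ with $\de_1U(1,0)=1$. The profiles of $G$ are the functions $\kappa^2U(\cdot/\kappa)$, $\kappa>0$.
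\end{thm}

For $e\in\mathbb S^{n-2}$ and a symmetric $2\times2$ matrix $M$, set
\[
F_e(M):=F\big(M_{11}\,e\otimes e+M_{12}(e\otimes\be_n+\be_n\otimes e)+M_{22}\,\be_n\otimes\be_n\big).
\]
Let $U_e$ be the normalized profile of $F_e$, and define for $0<r\le1$
\[
\psi_e(r):=\de_1U_e(r,0),\qquad \psi_F(r):=\sup_{e\in\mathbb S^{n-2}}\psi_e(r).
\]
If $F$ is convex and $1$-homogeneous, the blow-ups of \cite{CFR24} are profiles. Hence in that case $\psi_e(r)=r^{\alpha_F(e)}$ and $\psi_F(r)=r^{\alpha_F}$.

\subsection{Optimal regularity}
Our main result says that $\psi_F$ is the optimal modulus of continuity of $\nabla u$.

\begin{thm}\label{thm.main}
Let $F$ satisfy \eqref{eq.F}, and assume that $F$ is convex or that $n=2$. Let $u$ solve \eqref{eq.P}, with $\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^3}\le1$. Then
\begin{equation}\label{eq.main}
|\nabla u(x)-\nabla u(y)|\le C\,\psi_F(|x-y|)
\end{equation}
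whenever $x,y\in B_{1/2}^+$ or $x,y\in B_{1/2}^-$. Conversely, for each $r<\frac12$ there are $e\in\mathbb S^{n-2}$ and such a solution, with $\varphi=0$, for which $|\nabla u(re)-\nabla u(0)|\ge C^{-1}\psi_F(r)$.

Moreover, if $0$ is a regular free boundary point, there are $e\in\mathbb S^{n-2}$ and $\kappa>0$ such that, as $x\to0$,
\begin{equation}\label{eq.exp}
u(x)=\varphi(x')+\de_nu(0)\,x_n+\kappa^2U_e\Big(\frac{x'\cdot e}\kappa,\frac{x_n}\kappa\Big)+O\big(|x|^{1+\sigma}\psi_e(|x|)\big).
\end{equation}
The constants $C$ and $\sigma>0$ are universal.
\end{thm}

The profile in \eqref{eq.exp} has size $r\psi_e(r)$ in $B_r$, so the error is smaller by a power. For convex $1$-homogeneous $F$ and $\varphi=0$ we recover the main theorem of \cite{CFR24}, now with universal constants.

\subsection{Convex operators}
We next show that $\psi_F(r)\le C\sqrt r$ whenever $F$ is convex.

\begin{thm}\label{thm.half}
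Let $F$ be convex and satisfy \eqref{eq.F}. Then every solution of \eqref{eq.P} satisfies
\[
\|u\|_{C^{1,1/2}(B_{1/2}^+)}+\|u\|_{C^{1,1/2}(B_{1/2}^-)}\le C\big(\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^3}\big)
\]
with $C$ universal.

Furthermore, $\alpha_F\ge\frac12$. Equality holds if and only if there is a symmetric matrix $N\ne0$, with $N_{ij}=0$ for $i,j<n$, such that $F(tN)=0$ for all $t\in\R$. Every number in $[\frac12,1)$ equals $\alpha_F$ for some convex uniformly elliptic $F$.
\end{thm}

\subsection{Non-homogeneous operators}
The power decay of $\omega_F$ required in \cite{CFR24} can be relaxed to a Dini condition, and no further.

\begin{thm}\label{thm.dini}
\textup{(a)} Let $F$ be convex and satisfy \eqref{eq.F}, and let $\int_0^1\omega_F(\tau)\frac{d\tau}\tau\le I<\infty$. Then
\[
C^{-1}r^{\alpha_F}\le\psi_F(r)\le Cr^{\alpha_F}\qquad\text{for }0<r\le1,
\]
with $C=C(n,\lambda,\Lambda,I)$. In particular, solutions are $C^{1,\alpha_F}$ on each side of the obstacle.

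\textup{(b)} Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(\tau)\frac{d\tau}\tau=\infty$. In every dimension there are a convex uniformly elliptic $F$ with $\omega_F\le C\omega$, and a solution of \eqref{eq.P} with $\varphi=0$ that is not in $C^{1,\alpha_F}(B_{1/2}^+)$.
\end{thm}

\subsection{Non-convex operators}
The planar case of Theorem~\ref{thm.main} needs a first $C^{1,\alpha}$ estimate without convexity. We prove it in all dimensions.

\begin{thm}\label{thm.nonconvex}
Let $F$ satisfy \eqref{eq.F}. There are universal $\alpha>0$ and $C$ such that every solution of \eqref{eq.P} satisfies
$\|u\|_{C^{1,\alpha}(B_{1/2}^\pm)}\le C(\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^2})$.
\end{thm}

Convexity cannot be dropped from Theorem~\ref{thm.half} in any dimension, nor from Theorem~\ref{thm.main} when $n\ge6$; see Remark~\ref{rem.sharp}. We do not know whether Theorem~\ref{thm.main} holds for all $F$ when $3\le n\le5$, or for concave $F$ when $n\ge3$.

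\subsection{Sketches of the proofs}
\subsubsection{Profiles and the exponent $\frac12$}
A planar equation can be written as $U_{22}+g(U_{11},U_{12})=0$, and then $V=\de_1U$ solves a quasilinear equation. It is classical that the Legendre transform linearizes such equations. (A partial Legendre transform of $u$ was used in \cite{KPS15} for a different purpose.) Here it sends the slit plane to the half-plane $\{(a,b):a>0\}$, and $V$ to the Poisson kernel $P$ of a linear operator. We construct profiles by reversing this procedure. Theorem~\ref{thm.half} then comes from the monotonicity formula
\[
\frac{d}{da}\int_\R P(a,b)\,db=-\int_\R g_{bb}\,P\,db\le0,
\]
because the integral on the left, at $a=V(r,0)/r$, is comparable to $V(r,0)^2/r$.

\subsubsection{Optimal regularity}
As in \cite{CFR24}, which builds on \cite{FRS23}, we look at the first scale at which the solution is large. We show that at all smaller scales it is two-dimensional up to a power error. We also take from \cite{CFR24} the idea of restricting $\de_eu$ to a plane, where it solves a divergence form equation with an error in $L^p$, $p>2$. That paper then approximates $u$ by multiples of the blow-up, which requires $F$ to be close to homogeneous. We instead trap planar solutions between members of the ordered family $\kappa V(\cdot/\kappa)$, and show that $\log\kappa$ converges as the scale decreases.

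\subsection{Structure of the paper}
Section~\ref{sec.2} collects preliminary results, and Section~\ref{sec.3} proves Theorem~\ref{thm.profile}. Sections~\ref{sec.4} and~\ref{sec.5} contain the proof of Theorem~\ref{thm.main}. Theorems~\ref{thm.half}, \ref{thm.dini}, and~\ref{thm.nonconvex} are proved in Sections~\ref{sec.6}, \ref{sec.7}, and~\ref{sec.8}.

\section{Preliminaries}\label{sec.2}

\subsection{Notation}
Unless stated otherwise, $c$ and $C$ are positive universal constants, and $A\asymp B$ means $cB\le A\le CB$. We set $\|v\|_r:=\|v\|_{L^\infty(B_r)}$. For a function $v$ on $\R^2$ and $r>0$ we write $v(r):=v(r,0)$.

We say that $h\in\mathcal S(\delta)$ if $\mathcal P^-(D^2h)\le\delta$ and $\mathcal P^+(D^2h)\ge-\delta$ in the viscosity sense. For this class we use the Harnack inequality \cite{CC95} and, at a flat boundary, the Carleson, Lipschitz, and Hopf estimates \cite[Section 2]{SS14}. If $u$ solves \eqref{eq.P} and $\tau\perp\be_n$, then $\de_\tau(u-\varphi)$ vanishes on $Z$ and belongs to $\mathcal S(C|\tau|\|\varphi\|_{C^3})$ outside $Z$.

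The function $u(rx)/A$ solves the problem for the operator $tF(\cdot/t)$, where $t=r^2/A$. The class \eqref{eq.F} and its convex subclass are invariant under this change, and are compact under locally uniform convergence. Solutions are stable under locally uniform limits.

\subsection{Preliminary results}

\begin{prop}\label{prop.basic}
Assume that $F$ is convex or $n=2$. Let $u$ solve \eqref{eq.P}, and let $K_0=\|u\|_1+\|\varphi\|_{C^3}$. For a universal $\bar\alpha>0$ we have:

\textup{(a)} $\|u\|_{C^{1,\bar\alpha}(B_{7/8}^\pm)}\le CK_0$, and $D^2_{x'}u\ge-CK_0$ in $B_{7/8}$.

\textup{(b)} Let $w=u-\varphi-tx_n$ with $t\in\R$. If $B_r(y)\subset B_1$ contains no free boundary point, then on each of the sets $B_{r/2}(y)\cap\{\pm x_n>0\}$,
\[
r^2|D^2w|+r^{2+\bar\alpha}[D^2w]_{C^{\bar\alpha}}\le C\big(\|w\|_{L^\infty(B_r(y))}+r^2\|\varphi\|_{C^3}\big).
\]
\end{prop}

\begin{proof}
For convex $F$, part (a) is \cite[Theorem 1.1 and Proposition 2.2]{Fer16} and a covering argument. For $n=2$ it is proved in Section~\ref{sec.8}, using only Lemma~\ref{lem.pos} and the definitions in Subsection~\ref{ssec.planar}.

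In (b), the set $B_r(y)\cap\{x_n=0\}$ either lies in $Z$ or misses $Z$. So the claim follows from the interior $C^{2,\alpha}$ estimates of Evans--Krylov and, for $n=2$, of Nirenberg (see \cite{CC95,FR22}), together with the boundary estimate \cite[Theorem 1.2]{SS14}.
\end{proof}

By (a), the two one-sided gradients of $u$ agree at free boundary points.

In the next two lemmas, $Z$ is any closed subset of $\{x_n=0\}$. The first is a version of \cite[Lemma 5]{ACS08}. The second is the usual oscillation step of a boundary Harnack argument; cf.~\cite{DS20}.

\begin{lem}\label{lem.pos}
There is a universal $\theta_\circ>0$ with the following property. Let $h\in C(B_{3/4})$ vanish on $Z$ and belong to $\mathcal S(\theta_\circ)$ outside $Z$. If $h\ge-\theta_\circ$ everywhere and $h\ge1$ where $|x_n|\ge\theta_\circ$, then $h\ge0$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $y\in B_{1/2}$ with $|y_n|<\theta_\circ$, and let $Q=\{|x'-y'|<\frac18,\ |x_n|<\theta_\circ\}$. For small $\theta_\circ$, the function $h+|x'-y'|^2-\frac{n\Lambda}\lambda x_n^2$ is a supersolution for $\mathcal P^-$ in $Q\setminus Z$, and it is nonnegative on $\de Q$ and on $Z$. Hence it is nonnegative at $y$, and $h(y)\ge0$.
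\end{proof}

\begin{lem}\label{lem.osc}
For each $A\ge1$ there is $\vartheta=\vartheta(A,n,\lambda,\Lambda)\in(0,\frac12)$ with the following property. Assume that $B_{3/4}\setminus Z$ contains a ball of radius $1/A$ centered on $\{x_n=0\}$. Let $h,q\in C(B_1)$ vanish on $Z$, with
\[
0\le h\le A,\qquad h(\be_n/2)=1,\qquad sh\le q\le th\quad\text{in }B_1
\]
for some $s<t$. Assume that $q-s'h\in\mathcal S(\vartheta(t-s))$ outside $Z$ for all $s'\in[s,t]$. Then $\tilde sh\le q\le\tilde th$ in $B_{1/2}$, for some $[\tilde s,\tilde t]\subset[s,t]$ of length $(1-\vartheta)(t-s)$.
\end{lem}

\begin{proof}
Let $d=t-s$. One of $q-sh$ and $th-q$, say the first, is at least $d/2$ at $\be_n/2$. We apply the Harnack inequality along chains that cross the thin space inside the given ball. This gives $q-sh\ge(c-C\vartheta)d$ in $B_{3/4}\cap\{|x_n|\ge\theta_\circ\}$, with $c$ and $C$ depending on $A$. Hence $q-(s+\vartheta d)h$ is at least $(c-C\vartheta-A\vartheta)d$ in that set, and at least $-A\vartheta d$ everywhere. For small $\vartheta$, Lemma~\ref{lem.pos} shows that it is nonnegative in $B_{1/2}$.
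\end{proof}

For convex $F$, the next classification is due to Ros-Oton and Serra \cite[Section~4]{RS17}. We reproduce their argument, since we also need it for non-convex planar operators.

\begin{prop}\label{prop.class}
Assume that $F$ is convex or $n=2$. Let $u\not\equiv0$ be a solution in $\R^n$ with zero obstacle. Suppose that $u$ is convex in $x'$, that $u(0)=|\nabla u(0)|=0$, and that $\|u\|_R=O(R^\mu)$ as $R\to\infty$ for some $\mu<2$. Then $u(x)=U(x'\cdot e,x_n)$ for some $e\in\mathbb S^{n-2}$ and some profile $U$ of $F_e$.
\end{prop}

\begin{proof}
The contact set $Z$ is convex and contains $0$. Let $\Sigma=\bigcap_{R>0}R^{-1}Z$ be its recession cone.

\emph{Step 1: $\Sigma$ has nonempty interior in $\R^{n-1}$.} Fix $\mu'\in(\mu,2)$. Choose $R_k\to\infty$ such that $R^{-\mu'}\|u\|_R$ attains its maximum over $[R_k,\infty)$ at $R_k$. By Proposition~\ref{prop.basic}(a), a subsequence of $u(R_k\,\cdot)/\|u\|_{R_k}$ converges in $C^1_{\rm loc}$ of each closed half-space. The limit $u_\infty$ is nonzero and subquadratic, has $u_\infty(0)=|\nabla u_\infty(0)|=0$, and solves an equation $F_\infty(D^2u_\infty)=0$ outside $\Sigma$.

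If $\Sigma$ had empty interior, $u_\infty$ would be $C^1$ across the thin space, and so it would solve the equation in $\R^n$. The interior $C^2$ estimates would then force $u_\infty\equiv0$.

\emph{Step 2: $u$ is two-dimensional.} Let $\tau\in-\Sigma$. By convexity, $\de_\tau u\ge0$ on $\{x_n=0\}$. Also, $\|\de_\tau u\|_R=O(R^{\mu-1})$. The boundary Lipschitz barrier in $B_R^\pm$ then gives $\de_\tau u(x)\ge-O(R^{\mu-2})|x_n|$, and letting $R\to\infty$ we get $\de_\tau u\ge0$ in $\R^n$.

If $Z$ were the whole thin space, $u$ would depend only on $x_n$, and so it would vanish. Hence there is a free boundary point, which we take as the origin during this step. The open cone $-\operatorname{int}\Sigma$ then misses $Z$. We may assume that it contains $\be_1$, so that $h=\de_1u\not\equiv0$ satisfies $|\nabla_{x'}u|\le A_0h$ for some $A_0$.

Since $h$ is nondecreasing in $x_1$, the Harnack inequality gives, for a large fixed $T$,
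\[
\|h\|_r\le\sup_{B_r(Tr\be_1)}h\le A\,h(r\be_n/2),
\]
with $A$ independent of $r$. Thus Lemma~\ref{lem.osc} applies at every scale to $q=\de_ju$, $1<j<n$. Iterating it from arbitrarily large scales shows that $\de_ju$ is a constant multiple of $h$.

\emph{Step 3: Conclusion.} We have found that $u=U(x'\cdot e,x_n)$, where $\de_1U\ge0$ and the contact set of $U$ is $\{x_2=0,\ x_1\le s\}$ for some $s\ge0$. By Hopf's lemma for $\de_1U$, the jump $\de_2U(x_1,0^+)-\de_2U(x_1,0^-)$ is strictly increasing on $(-\infty,s]$. It vanishes at both $0$ and $s$, so $s=0$.
\end{proof}

\subsection{Equations in the plane}\label{ssec.planar}
Given $G$ satisfying \eqref{eq.F} with $n=2$, we define $g=g(a,b)$ by
\[
G\begin{pmatrix}a&b\\ b&-g(a,b)\end{pmatrix}=0 .
\]
Then $G(M)$ and $M_{22}+g(M_{11},M_{12})$ have the same sign and comparable size. If $G$ is convex or $1$-homogeneous, so is $g$. Moreover, $g$ is \emph{admissible}: it is Lipschitz, $g(0)=0$, and $\nabla g$ lies a.e.\ in the compact convex set
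\[
\mathcal K=\big\{k\in\R^2:\ \tfrac\lambda\Lambda|\xi|^2\le k_1\xi_1^2+k_2\xi_1\xi_2+\xi_2^2\le\tfrac\Lambda\lambda|\xi|^2\ \text{ for all }\xi\in\R^2\big\}.
\]

We call an admissible function \emph{regular} if it is smooth, and linear near $0$. Every admissible $g$ has regular approximations $g_k$ with $|g_k-g|\le C/k$. Indeed, take a linear function $\ell$ with $\nabla\ell\in\mathcal K$, and mollify
\begin{equation}\label{eq.gk}
\max\big\{g-\tfrac1k,\ \min\{\ell,\ g+\tfrac1k\}\big\}
\end{equation}
with a radial kernel at a small scale. When $g$ is convex we take $\ell\le g$, and then $g_k$ is convex.

If $G(D^2U)=0$, then $v=\de_1U$ is a weak solution of
\[
\mathcal Q_gv:=\de_1\big(g(\nabla v)\big)+\de_{22}v=0 .
\]
A \emph{$g$-solution} in $B_r$ is a function $v\in H^1(B_r)\cap C(\overline{B_r})$ that vanishes on $S$ and solves $\mathcal Q_gv=0$ in $B_r\setminus S$. For any $v$ and $\tilde v$,
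\begin{equation}\label{eq.diff}
\mathcal Q_gv-\mathcal Q_g\tilde v=\dv\big(A\nabla(v-\tilde v)\big),\qquad A=\begin{pmatrix}k_1(x)&k_2(x)\\0&1\end{pmatrix},\quad k(x)\in\mathcal K,
\end{equation}
and this matrix is bounded and uniformly elliptic.

\begin{lem}\label{lem.linear}
Let $w$ be a $g$-solution in $B_r$, or the difference of two of them.

\textup{(i)} If $w\ge0$, then $\|w\|_{r/2}\le C\min\{w(r/2),w(r/4)\}$.

\textup{(ii)} There is a universal $\theta_1>0$ such that, if $w(r/2)>0$ and $w\ge-\theta_1w(r/2)$ in $B_r$, then $w\ge0$ in $B_{r/2}$.
\end{lem}

\begin{proof}
By \eqref{eq.diff}, $w$ solves a linear equation in divergence form. For such equations, the Carleson estimate and the boundary Harnack inequality hold at a flat boundary; see \cite{CFMS81}, and \cite{KKPT00} for non-symmetric matrices. We apply them on both sides of $S$ near $(-r/2,0)$, use the interior Harnack inequality on the rest of $\de B_{r/2}$ and along the positive axis, and then use the maximum principle.

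This gives (i). It also gives $w_2/w_2(r/2)\le Cw_1/w_1(r/2)$ in $B_{r/2}$, for any two positive solutions of the same linear equation that vanish on $S$. For (ii), write $w=w_1-w_2$, where $w_1$ and $w_2$ have boundary values $w^+$ and $w^-$. Then $w_2(r/2)\le\theta_1w_1(r/2)$, and so $w_2\le C\theta_1w_1$ in $B_{r/2}$.
\end{proof}

\section{Existence and uniqueness of profiles}\label{sec.3}

\subsection{Existence}
Let $D=\R^2\setminus S$ and $H=\{z=(a,b):a>0\}$. For a regular $g$ we consider the uniformly elliptic operator
\begin{equation}\label{eq.L}
\mathcal LP:=P_{aa}-g_bP_{ab}+g_aP_{bb}=\de_a(P_a-g_bP_b)+\de_b(g_aP_b).
\end{equation}
Its coefficients are constant near $0$. There it becomes the Laplacian in a complex coordinate $\zeta=\zeta(z)$ that is real-linear in $z$ and has $\operatorname{Re}\zeta=a$.

\begin{lem}\label{lem.P}
Let $g$ be regular. There is $P\in C^\infty(\overline H\setminus\{0\})$ with $\mathcal LP=0$ and $P>0$ in $H$, and $P=0$ on $\de H\setminus\{0\}$. Setting $p(R):=P(R,0)$, we have
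\begin{equation}\label{eq.Pest}
\frac{P(z)}a+|\nabla P(z)|\le C\,\frac{p(|z|)}{|z|},\qquad p(R')\le C\Big(\frac R{R'}\Big)^{c}p(R)\quad\text{for }R\le R'.
\end{equation}
Near $0$ we have $P=\operatorname{Re}\Phi(\zeta)$, where $\Phi(\zeta)-c_0/\zeta$ is holomorphic for some $c_0>0$.
\end{lem}

\begin{proof}
Solve $\mathcal LP_j=0$ in $H\cap\{1/j<|z|<j\}$, with data $a$ on the inner arc and $0$ on the rest of the boundary. By the Harnack, Carleson, and Schauder estimates, a subsequence of $P_j/P_j(1,0)$ converges to a positive solution $P$. The first bound in \eqref{eq.Pest} follows from the Carleson and boundary Lipschitz estimates, and from the interior $C^{1,\alpha}$ estimate for planar non-divergence equations \cite[Theorem 12.4]{GT}. None of these depends on the smoothness of the coefficients.

Let $M(R)=\max_{|z|=R}P\asymp p(R)$. The maximum principle for $P_j$ gives $P\le M(R)$ for $|z|\ge R$. Near the ends of the arc $|z|=2R$, the Lipschitz estimate gives $P\le M(R)/2$. The Harnack inequality for $M(R)-P$ then yields $M(2R)\le(1-c)M(R)$, which is the second bound.

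Finally, a positive harmonic function in a half-disc that vanishes on the punctured diameter has the stated form, with $c_0\ge0$. Since $p(R)\to\infty$ as $R\downarrow0$, we have $c_0>0$.
\end{proof}

\begin{lem}\label{lem.diffeo}
The map $X:=-\nabla P$ is a diffeomorphism from $H$ onto $D$.
\end{lem}

\begin{proof}
Let $z_0\in H$. The difference between $P$ and its tangent plane at $z_0$ is a nonzero solution of the same equation. By the Hartman--Wintner theorem \cite{HW53}, it vanishes at $z_0$ to a finite order $k(z_0)\ge2$, and its leading term is a harmonic polynomial in suitable linear coordinates. Thus $z_0$ is isolated in its fiber, and $X$ has local degree $-(k(z_0)-1)$ at $z_0$. In particular, $X$ is open. Also, $DX(z_0)$ is invertible if $k(z_0)=2$.

We have $|X|\to\infty$ as $z\to0$, and $X\to0$ as $z\to\infty$. On $\de H\setminus\{0\}$ we have $X=(-P_a,0)$ with $P_a>0$. Hence $X$ maps $\de H\setminus\{0\}$ onto $S\setminus\{0\}$, and $X:X^{-1}(D)\to D$ is proper. Since $D$ is connected, the number $\sum_{X(z)=x}(k(z)-1)$ does not depend on $x\in D$.

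We compute this number at $x=t\be_1$ with $t$ large. The preimages are close to $0$, and they are given by $\Phi'(\zeta)=-t$. By Rouch\'e's theorem this equation has two simple roots near $0$, namely $\pm\sqrt{c_0/t}\,(1+o(1))$. Only one of them lies in $H$. So each point of $D$ has exactly one preimage, and $DX$ is invertible there.

It remains to exclude that $X(z_0)\in S$ for some $z_0\in H$. In that case there would be points $z_j\in H$, leaving every compact subset of $H$, with $X(z_j)\to X(z_0)$. As $X$ is open, we can take $X(z_j)\in D$. Openness at $z_0$ would then give $X(z_j)$ a second preimage.
\end{proof}

\begin{prop}\label{prop.V}
For every admissible $g$ there is a function $V$ that is a $g$-solution in every ball, is positive and $C^1$ in $D$, has $V(1)=1$, and satisfies
\begin{gather}
\|V\|_r\le CV(r),\qquad |x|\,|\nabla V(x)|\le CV(|x|),\label{eq.V1}\\
\de_1V\ge0,\qquad x\cdot\nabla V\le V,\qquad \eps\le\frac{rV'(r)}{V(r)}\le1-\eps\label{eq.V2}
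\end{gather}
for a universal $\eps>0$. If $g$ is regular then, after multiplying $P$ by a constant,
\begin{equation}\label{eq.pV}
p\big(V(r)/r\big)\asymp V(r)\qquad\text{for all }r>0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: The Legendre transform.} Let $g$ be regular, and define $V$ in $D$ by
\[
V(X(z))=P(z)+z\cdot X(z).
\]
At $x=X(z)$ we have
\[
\nabla V=z,\qquad D^2V=-(D^2P)^{-1},\qquad W:=V-x\cdot\nabla V=P(z)>0 .
\]
So $\de_1V>0$, and $\mathcal LP=0$ becomes $g_a(\nabla V)V_{11}+g_b(\nabla V)V_{12}+V_{22}=0$. This is the equation $\mathcal Q_gV=0$.

As $x$ approaches a point of $S$, the point $z$ approaches $\de H\setminus\{0\}$ or infinity. Hence $V\to0$, by \eqref{eq.Pest} and because $P=P_b=0$ on $\de H\setminus\{0\}$. As $|x|\to\infty$ we have $z\to0$. Thus $V(tx)/t$, which is decreasing in $t$ since $W>0$, tends to $0$ as $t\to\infty$. Therefore $V>0$ in $D$.

\emph{Step 2: Growth.} We apply to $V$ the estimates used in Lemma~\ref{lem.P}, now on both sides of $S$. With the maximum principle, they give \eqref{eq.V1}, $V(r/2)\asymp V(r)$, and $\|V\|_{r/2}\le(1-c)\|V\|_r$.

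Let $q(r)=\inf_{B_r^+}V/x_2$, so that $q(r)\le CV(r)/r$. The function $V-q(r)x_2$ is a nonnegative solution of the non-divergence equation in $B_r\setminus S$, and it equals $V(r/2)$ at $(r/2,0)$. The Harnack inequality and Hopf's lemma give $q(r/2)\ge q(r)+cV(r)/r$. Hence $q(r)\asymp V(r)/r$ and $q(r/2)\ge(1+c)q(r)$.

Consequently $2\theta V(r)\le V(\theta r)\le V(r)/2$ for a small universal $\theta$. Equivalently,
\[
\int_{\theta r}^rV'(s)\,ds\ge\frac{V(r)}2,\qquad\int_{\theta r}^r\frac{W(s)}{s^2}\,ds\ge\frac{V(r)}r .
\]
Translations and the dilations $\kappa V(\cdot/\kappa)$ preserve the equation $\mathcal Q_gV=0$. So $\de_1V$ and $W$ are positive solutions of its linearization, which is in divergence form. By the Harnack inequality, $rV'(r)\ge\eps V(r)$ and $V(r)-rV'(r)=W(r)\ge\eps V(r)$. This proves \eqref{eq.V2}.

The point $z=\nabla V(r,0)$ satisfies $a\asymp|z|\asymp V(r)/r$ and $P(z)=W(r)\asymp V(r)$. The Harnack inequality for $P$ now gives \eqref{eq.pV}. Replacing $P$ by $\kappa P$ replaces $V$ by $\kappa V(\cdot/\kappa)$, so we can arrange that $V(1)=1$.

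\emph{Step 3: General $g$.} Let $V_k$ correspond to the approximations $g_k$. We have $|\nabla V_k|\le C\max\{|x|^{\eps-1},1\}$, and uniform interior $C^{1,\alpha}$ bounds in $D$. A subsequence therefore converges locally uniformly in $\R^2$, in $C^1_{\rm loc}(D)$, and in $H^1_{\rm loc}(\R^2)$. The limit has all the required properties.
\end{proof}

The constant $\eps$ is fixed from now on. We set
\[
V_\kappa:=\kappa V(\cdot/\kappa),\qquad V^t:=V_{\exp t}.
\]
These are $g$-solutions satisfying \eqref{eq.V1} and \eqref{eq.V2}. By \eqref{eq.V2}, for $s\le t$ we have $V^s\le V^t$ in $\R^2$ and
\begin{equation}\label{eq.fam1}
\exp(\eps(t-s))\le V^t(r)/V^s(r)\le\exp(t-s).
\end{equation}
Together with Lemma~\ref{lem.linear}(i), this gives, for $0\le t-s\le T$,
\begin{equation}\label{eq.fam2}
c(t-s)V^s(r)\le(V^t-V^s)(r/2)\le\|V^t-V^s\|_r\le C_T(t-s)V^s(r).
\end{equation}

\subsection{Uniqueness}
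When $v(r/2)>0$, we define $t_v(r)$ and $E_v(r)$ by
\[
V^{t_v(r)}(r/2)=v(r/2),\qquad E_v(r):=\frac{\|v-V^{t_v(r)}\|_r}{V^{t_v(r)}(r)} .
\]

\begin{lem}\label{lem.decay}
There is a universal $\sigma_0>0$ such that, if $v\ge0$ is a nonzero $g$-solution in $B_r$ and $\rho\le\frac14$, then
\[
E_v(\rho r)\le C\rho^{\sigma_0}\min\{E_v(r),1\},\qquad|t_v(\rho r)-t_v(r)|\le CE_v(r).
\]
\end{lem}

\begin{proof}
Replacing $v$ by $v(r\,\cdot)/r$, we assume that $r=1$. Let $t_0=t_v(1)$ and $E=E_v(1)$. We may assume that $E>0$.

\emph{Step 1.} We claim that $V^{t_0-T}\le v\le V^{t_0+T}$ in $B_{1/4}$, for some $T\le C\min\{E,1\}$. Let $w$ be either $v-V^{t_0-T}$ or $V^{t_0+T}-v$.

If $T\le1$, then $w\ge-EV^{t_0}(1)$ in $B_1$, and $w(\frac12)\ge cTV^{t_0}(1)$. By Lemma~\ref{lem.linear}(ii), the choice $T=C_1E$ works for a large universal $C_1$, provided that $C_1E\le1$.

Otherwise we take $T$ large and universal, and use Lemma~\ref{lem.linear}(i) and \eqref{eq.fam1}. After division by $v(\frac12)$, the first choice of $w$ is at least $-C\exp(-\eps T)$ in $B_{1/2}$, and at least $c-C\exp(-\eps T)$ at $(\frac14,0)$. The second is at least $-C$ in $B_{1/2}$, and at least $c\exp(\eps T)-C$ at $(\frac14,0)$. In both cases Lemma~\ref{lem.linear}(ii) applies in $B_{1/2}$.

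\emph{Step 2.} Suppose that $V^s\le v\le V^t$ in some $B_R$, with $0<d:=t-s\le2T$. By \eqref{eq.fam2}, one of $v-V^s$ and $V^t-v$, say the first, is at least $c\,dV^s(R)$ at $(R/2,0)$. Then $w=v-V^{s+\vartheta d}$ satisfies
\[
w\ge-C\vartheta\,dV^s(R)\quad\text{in }B_R,\qquad w(R/2)\ge(c-C\vartheta)\,dV^s(R).
\]
For a small universal $\vartheta$, Lemma~\ref{lem.linear}(ii) gives $w\ge0$ in $B_{R/2}$.

By iteration we find nested intervals $[s_k,t_k]\subset[t_0-T,t_0+T]$, $k\ge2$, of length at most $CT2^{-k\sigma_0}$, such that $V^{s_k}\le v\le V^{t_k}$ in $B_{2^{-k}}$. If $\rho\le2^{-k}$, then $t_v(\rho)\in[s_k,t_k]$, and $E_v(\rho)\le C(t_k-s_k)$ by \eqref{eq.fam2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.profile}]
Since $D$ is simply connected and $\mathcal Q_gV=0$, there is $V^*\in C^1(D)$ with $\nabla V^*=(\de_2V,-g(\nabla V))$. There is then $U\in C^2(D)$ with $\nabla U=(V,V^*)$. It satisfies
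\begin{equation}\label{eq.D2U}
G(D^2U)=0,\qquad|D^2U(x)|\le CV(|x|)/|x|\qquad\text{in }D.
\end{equation}
Hence $U$ is $C^1$ up to the boundary of each half-plane. We choose the constants of integration so that $U(0)=|\nabla U(0)|=0$. Then $U=0$ on both sides of $S$, and $U>0$ on the positive axis.

For $x_1\le0$ we have $U(x_1,x_2)\le U(0,x_2)=o(|x_2|)$. So, for $\delta>0$, no smooth function touches $U-\delta|x_2|$ from below at a point of $\{x_2=0\}$. Thus $U-\delta|x_2|$ is a supersolution in $\R^2$, and so is $U$. This shows that $U$ is a profile, and so is $U_\kappa:=\kappa^2U(\cdot/\kappa)$.

Let $\tilde U$ be any profile. By Proposition~\ref{prop.basic}, $|D^2\tilde U(x)|=O(|x|^{\bar\alpha-1})$ on bounded sets. So $v=\de_1\tilde U\ge0$ is a nonzero $g$-solution in every ball. Lemma~\ref{lem.decay} gives $E_v(r)\le C(r/R)^{\sigma_0}$ for all large $R$, and therefore $v=V_\kappa$ for some $\kappa$. The equation then gives $D^2\tilde U=D^2U_\kappa$ in $D$, whence $\tilde U=U_\kappa$. By \eqref{eq.fam1}, $V_\kappa(1)=1$ only for $\kappa=1$.
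\end{proof}

Integrating \eqref{eq.D2U} along rays, and using $U(r,0)=\int_0^rV\ge rV(r)/2$, we also obtain
\begin{equation}\label{eq.Usize}
\|U_\kappa\|_r\asymp rV_\kappa(r).
\end{equation}

\section{Expansion around regular points}\label{sec.4}

We begin with a perturbed version of Lemma~\ref{lem.decay}.

\begin{prop}\label{prop.pert}
Let $g$ be admissible. Let $v\in H^1(B_1)\cap C(\overline{B_1})$ be nonnegative and nonzero, vanish on $S$, and solve $\mathcal Q_gv=\de_1f$ in $B_1\setminus S$. Assume that, for $0<s\le r\le1$,
\[
\|v\|_r\le Av(r/2),\qquad v(s)\le A(s/r)^\gamma v(r),\qquad|f(x)|\le\delta(|x|)\frac{v(|x|)}{|x|},
\]
where $\gamma\in(0,1)$, the function $\delta$ is nondecreasing, and $\delta(1)+\int_0^1\delta(r)\frac{dr}r\le A$. Then there is $\kappa>0$ such that $v(r)\asymp V_\kappa(r)$ for $r\le1$. If moreover $\delta(r)\le Ar^\gamma$, then
\[
\|v-V_\kappa\|_r\le Cr^\sigma V_\kappa(r)\qquad\text{for }r\le1.
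\]
Here all constants, including $\sigma>0$, depend only on $A$, $\gamma$, $\lambda$, and $\Lambda$.
\end{prop}

\begin{proof}
Let $\rho\le\frac14$ be a power of $2$ such that $C\rho^{\sigma_0}\le\frac12$ in Lemma~\ref{lem.decay}. We claim that, for $r\le1$,
\begin{equation}\label{eq.rec}
E_v(\rho r)\le\tfrac12E_v(r)+C\delta(r),\qquad|t_v(\rho r)-t_v(r)|\le C\big(E_v(r)+\delta(r)\big).
\end{equation}
The first hypothesis gives $v(\rho r/2)\asymp v(r/2)\asymp\|v\|_r$. Hence $E_v\le C$ and, by \eqref{eq.fam1}, $|t_v(\rho r)-t_v(r)|\le C$. So we only need to prove \eqref{eq.rec} when $\delta(r)$ is small.

Let $\tilde v\ge0$ be the $g$-solution in $B_r$ with the boundary values of $v$. It exists because $-\mathcal Q_g$ is strongly monotone, by \eqref{eq.diff}, and all boundary points of $B_r\setminus S$ are regular. By \eqref{eq.diff} and \cite[Theorem 8.16]{GT},
\[
\|v-\tilde v\|_r\le Cr^{\gamma/(2+\gamma)}\|f\|_{L^{2+\gamma}(B_r)}\le C\delta(r)\,v(r/2).
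\]
In the last step we used that $(1-\gamma)(2+\gamma)<2$. By \eqref{eq.fam1} and \eqref{eq.fam2}, it follows that $|t_v-t_{\tilde v}|+|E_v-E_{\tilde v}|\le C\delta(r)$ at both radii $r$ and $\rho r$. Now \eqref{eq.rec} follows from Lemma~\ref{lem.decay} applied to $\tilde v$.

Since $\sum_k\delta(\rho^k)\le C$, we get $\sum_kE_v(\rho^k)\le C$. So $t_v(\rho^k)$ converges to some $\log\kappa$, and stays within distance $C$ of it. This is the first conclusion. If $\delta(r)\le Ar^\gamma$, then \eqref{eq.rec} gives $E_v(\rho^k)+|t_v(\rho^k)-\log\kappa|\le C\rho^{k\sigma}$, and \eqref{eq.fam2} yields the second.
\end{proof}

In the rest of this section, $F$ and $u$ are as in Theorem~\ref{thm.main}, and $x_\circ\in B_{3/4}$ is a free boundary point. We fix $\mu\in[2-\eps/2,2)$ and set, for $r\le\frac18$,
\[
w(x):=(u-\varphi)(x_\circ+x)-\de_nu(x_\circ)x_n,\qquad N(r):=\|w\|_r,\qquad\Theta(r):=r^{-\mu}N(r).
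\]
Then $w(0)=|\nabla w(0)|=0$ and $N\le C$. We still denote by $Z$ the translated contact set.

By \eqref{eq.V2} and \eqref{eq.Usize}, we can fix a universal $\rho\in(0,\frac12)$ such that every profile $U$ with $\|U\|_1=1$, of any operator satisfying \eqref{eq.F}, obeys
\begin{equation}\label{eq.rho}
4\rho^{2-\eps/2}\le\|U\|_\rho\le\tfrac12\rho^{1+\eps/2}.
\end{equation}

\begin{lem}\label{lem.compact}
Let $\eta>0$, and let $K$ be large depending on $\eta$, $\mu$, $n$, $\lambda$, $\Lambda$. Suppose that
\begin{equation}\label{eq.good}
\Theta(r)\ge\rho^2\max\Big\{K,\ \max_{[r,1/8]}\Theta\Big\}.
\end{equation}
Then $r\le\frac1{16}$, and there are $\nu\in\mathbb S^{n-2}$ and a profile $U$ of some operator satisfying \eqref{eq.F}, with $\|U\|_1=1$, such that
\begin{equation}\label{eq.close}
\Big\|\frac{w(rx)}{N(r)}-U(x'\cdot\nu,x_n)\Big\|_{C^1(B_2^\pm)}\le\eta .
\end{equation}
\end{lem}

\begin{proof}
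Suppose that this fails along a sequence of operators, solutions, and radii with $K\to\infty$. Then $r\to0$ and $r^2/N(r)\to0$. The functions $w_r=w(r\,\cdot)/N(r)$ satisfy
\[
\|w_r\|_1=1,\qquad\|w_r\|_R\le\rho^{-2}R^\mu\quad\text{for }1\le R\le\tfrac1{8r},\qquad D^2_{x'}w_r\ge-\frac{Cr^2}{N(r)} .
\]
Let $\varphi_r$ be the same rescaling of $\varphi$ minus its tangent plane at $x_\circ$. Then $\varphi_r\to0$ in $C^3_{\rm loc}$, and $w_r+\varphi_r$ solves the problem with obstacle $\varphi_r$ for a rescaled operator. By Proposition~\ref{prop.basic}(a), a subsequence converges in $C^1_{\rm loc}$ of each closed half-space. The limit satisfies the hypotheses of Proposition~\ref{prop.class} for a limit operator, a contradiction.
\end{proof}

We write $U_{e,\kappa}$ and $V_{e,\kappa}$ for the functions $U_\kappa$ and $V_\kappa$ associated with $F_e$.

\begin{prop}\label{prop.exp}
There is $K=K(\mu,n,\lambda,\Lambda)>\Theta(\frac18)$ with the following property. Suppose that $\sup\Theta>K$, and let $r_1$ be the largest radius with $\Theta(r_1)=K$. Then there are $e\in\mathbb S^{n-2}$ and $\kappa>0$ such that, for $r\le r_1$,
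\[
N(r)\asymp rV_{e,\kappa}(r),\qquad\|w-U_{e,\kappa}(x'\cdot e,x_n)\|_r\le C(r/r_1)^\sigma N(r).
\]
The constants in these two estimates, including $\sigma>0$, are universal.
\end{prop}

\begin{proof}
We take $\eta\le\rho^2/2$ small and universal, and then $K$ large. The letters $\gamma$ and $\sigma$ denote positive universal exponents that may decrease from line to line.

\emph{Step 1: \eqref{eq.close} holds for all $r\le r_1$.} Call $r\le r_1$ a \emph{record} if $\Theta(r)=\max_{[r,1/8]}\Theta$. Then $r_1$ is a record, and every record satisfies \eqref{eq.good}.

If $r$ is a record, \eqref{eq.rho} and \eqref{eq.close} give $\Theta(\rho r)\ge2\Theta(r)$. So a maximum point $r'$ of $\Theta$ in $[\rho r,r]$ is again a record, and $r'\le r/\sqrt2$ because $N$ is nondecreasing. It follows that, for every $r\le r_1$, the interval $[\rho r,r]$ contains a record $r'$. Since $\Theta(r)\ge\rho^2\Theta(r')$, condition \eqref{eq.good} holds for all $r\le r_1$.

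Hence \eqref{eq.close} holds for all $r\le r_1$, with $U$ and $\nu$ depending on $r$. Iterating \eqref{eq.rho}, and using $N(r_1)\ge Kr_1^2$, we obtain for $s\le r\le r_1$
\begin{equation}\label{eq.N}
c\Big(\frac sr\Big)^{2-\eps/2}\le\frac{N(s)}{N(r)}\le C\Big(\frac sr\Big)^{1+\eps/2},\qquad r^2\le\frac CK\Big(\frac r{r_1}\Big)^{\eps/2}N(r).
\end{equation}
By \eqref{eq.Usize} and the Harnack inequality for $\de_1U$, the estimate \eqref{eq.close} also gives
\begin{equation}\label{eq.grad}
\|\nabla w\|_{2r}\le C\frac{N(r)}r,\qquad|\nabla_{x'}w(r\be_n/2)|\ge c\frac{N(r)}r,\qquad Z\cap B_{r/8}(r\nu/2)=\varnothing.
\end{equation}

\emph{Step 2: The direction $e$.} Rotate the $x'$ variables so that $\nu=\be_1$ at scale $r_1$. Let $\tau=\be_1$, or $\tau=\be_1\pm8n\be_j$ with $1<j<n$. By \eqref{eq.close}, the function $\de_\tau w(2r_1x)\,r_1/N(r_1)$ is within $C\eta$ of $\de_1U(2x_1,2x_n)$ in $B_1$. It belongs to $\mathcal S(C/K)$ outside the contact set. Lemma~\ref{lem.pos} therefore yields
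\[
\de_1w\ge0,\qquad|\de_jw|\le\tfrac1{8n}\de_1w\qquad\text{in }B_{r_1}.
\]

We now apply Lemma~\ref{lem.osc} at the scales $r=2^{-k}r_1$ to $h=\de_1w$ and $q=\de_jw$, both divided by $\de_1w(r\be_n/2)$. By \eqref{eq.grad}, the constant $A$ is universal. The right-hand sides have size $Cr^3/N(r)\le C2^{-k}/K$, while the $k$-th interval has length $(1-\vartheta)^k/(4n)$. So the lemma applies for every $k$ when $K$ is large.

The intervals shrink to a number $\ell_j$ with $|\ell_j|\le\frac1{8n}$. Let $e$ be the unit vector in the direction $(1,\ell_2,\dots,\ell_{n-1})$. For every unit vector $\tau$ orthogonal to $e$ and $\be_n$ we get
\begin{equation}\label{eq.tau}
\|\de_\tau w\|_r\le C(r/r_1)^\gamma N(r)/r\qquad\text{for }r\le r_1.
\end{equation}

Let $\mathcal C$ be the open cone of vectors in the thin space that make an angle less than $\pi/4$ with $e$. In $B_{r_1}$ we have $\de_ew\ge\frac12\de_1w$, and $w$ is nondecreasing in all directions of $\mathcal C$. As $0$ is a free boundary point, it follows that
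\begin{equation}\label{eq.cone}
-\mathcal C\cap B_{r_1}\subset Z,\qquad\mathcal C\cap B_{r_1}\cap Z=\varnothing .
\end{equation}

\emph{Step 3: Restriction to a plane.} Let $g$ correspond to $F_e$, and define for $y\in\R^2$
\[
\bar w(y)=w(y_1e+y_2\be_n),\qquad v=\de_1\bar w,\qquad f=\de_{22}\bar w+g(\nabla v).
\]
In $B_{r_1}$ we have $v\ge0$, $v=0$ on $S$, and $\mathcal Q_gv=\de_1f$ outside $S$.

Let $x=y_1e+y_2\be_n$ with $|y|=r\le r_1/2$. By \eqref{eq.cone}, the ball $B_{r/2}(x)$ contains no free boundary point. So Proposition~\ref{prop.basic}(b) gives
\begin{equation}\label{eq.C2}
r^2|D^2w|+r^{2+\bar\alpha}[D^2w]_{C^{\bar\alpha}}\le CN(r)
\end{equation}
in $B_{r/4}(x)$, on each side of the thin space. In particular, $v\in H^1(B_{r_1/2})$ by \eqref{eq.N}. Interpolating between \eqref{eq.tau} and \eqref{eq.C2}, we get
\[
|\nabla\de_\tau w(x)|\le C(r/r_1)^\gamma N(r)/r^2\qquad\text{for unit }\tau\perp e,\be_n.
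\]
By \eqref{eq.N}, $|D^2\varphi|$ obeys the same bound. Since $F(D^2w+D^2\varphi)=0$ outside $Z$, we conclude that
\begin{equation}\label{eq.f}
|f(y)|\le C|F_e(D^2\bar w(y))|\le C(r/r_1)^\gamma N(r)/r^2 .
\end{equation}

For $r\le r_1$, \eqref{eq.cone} allows us to apply the Harnack inequality to $\de_ew$ along the arc from $r\be_n/2$ to $re/2$. With \eqref{eq.grad}, this gives $v(r/2)\ge cN(r)/r-Cr^2$. Hence, by \eqref{eq.N},
\[
v(r)\asymp\|v\|_r\asymp N(r)/r\qquad\text{for }r\le r_1/2.
\]
Proposition~\ref{prop.pert} now applies, with universal constants, to $v(r_2\,\cdot)/r_2$, where $r_2=r_1/2$. We obtain $\kappa>0$ such that
\begin{equation}\label{eq.vV}
N(r)\asymp rV_{e,\kappa}(r),\qquad\|v-V_{e,\kappa}\|_r\le C(r/r_1)^\sigma V_{e,\kappa}(r)
\end{equation}
for $r\le r_1/2$. By \eqref{eq.N} and \eqref{eq.grad}, these bounds extend to $r\le r_1$.

\emph{Step 4: Conclusion.} Let $d=\bar w-U_{e,\kappa}$. Then $d(0)=|\nabla d(0)|=0$, and
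\[
\de_1d=v-V_{e,\kappa},\qquad|\de_{22}d|\le|f|+C|\nabla(v-V_{e,\kappa})| .
\]
The profile $U_{e,\kappa}$ also satisfies \eqref{eq.C2}. Interpolating with \eqref{eq.vV}, and using \eqref{eq.f}, we find
\[
|\de_{22}d(0,\pm r)|\le C(r/r_1)^\sigma N(r)/r^2\qquad\text{for }r\le r_1/2.
\]
We integrate twice along the $y_2$-axis, using \eqref{eq.N}, and then once in $y_1$, using \eqref{eq.vV}. This gives $\|d\|_r\le C(r/r_1)^\sigma N(r)$. Finally, \eqref{eq.tau} gives the same bound for $w(x)-\bar w(x'\cdot e,x_n)$. This proves the second estimate for $r\le r_1/2$. For $r_1/2\le r\le r_1$ it follows from the first one and \eqref{eq.Usize}.
\end{proof}

\section{Optimal regularity}\label{sec.5}

By \eqref{eq.V2}, for $0<s\le r\le1$ we have
\begin{equation}\label{eq.psi}
(s/r)^{1-\eps}\psi_F(r)\le\psi_F(s)\le(s/r)^\eps\psi_F(r),\qquad\psi_F(1)=1,
\end{equation}
and the same holds for each $\psi_e$.

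\begin{proof}[Proof of Theorem~\ref{thm.main}]
\emph{Step 1: Growth at free boundary points.} Take $\mu=2-\eps/2$ in Section~\ref{sec.4}, so that $K$ is universal. We claim that
\begin{equation}\label{eq.growth}
N(r)\le Cr\psi_F(r)\qquad\text{for }r\le\tfrac18 .
\end{equation}
This follows from \eqref{eq.psi} if $\Theta(r)\le K$. Otherwise Proposition~\ref{prop.exp} applies and $r<r_1$. At the radius $r_1$ it gives
\[
V_{e,\kappa}(r_1)\le CKr_1^{\mu-1}\le CKV_{e,1}(r_1).
\]
So $\kappa\le C$ by \eqref{eq.fam1}. Using \eqref{eq.fam1} again, $N(r)\le CrV_{e,\kappa}(r)\le Cr\psi_e(r)$.

\emph{Step 2: The modulus of continuity.} Let $x\in B_{5/8}^+$, and let $d\ge x_n$ be its distance to the free boundary. If $d<\frac1{16}$, we combine Proposition~\ref{prop.basic}(b) with \eqref{eq.growth} at a nearest free boundary point, and obtain $|D^2u(x)|\le C\psi_F(d)/d$. If $d\ge\frac1{16}$, then $|D^2u(x)|\le C$. In both cases \eqref{eq.psi} gives
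\[
|D^2u(x)|\le C\psi_F(x_n)/x_n .
\]
Let $x,y\in B_{1/2}^+$ with $h=|x-y|<\frac18$. We integrate along the polygonal path through $x$, $x+h\be_n$, $y+h\be_n$, and $y$. This gives
\[
|\nabla u(x)-\nabla u(y)|\le C\int_0^h\frac{\psi_F(t)}t\,dt+C\psi_F(h)\le C\psi_F(h).
\]
For $h\ge\frac18$ we use Proposition~\ref{prop.basic}(a). The same argument works in $B_{1/2}^-$, and \eqref{eq.main} follows.

\emph{Step 3: Optimality and expansion.} By \eqref{eq.fam1} and \eqref{eq.Usize}, the solution $u=U_{e,\kappa}(x'\cdot e,x_n)$ has $\|u\|_1\le1$ for a small universal $\kappa$. It satisfies $|\nabla u(re)-\nabla u(0)|\ge\kappa\psi_e(r)$, and we can choose $e$ with $\psi_e(r)\ge\psi_F(r)/2$.

Finally, at a regular point \eqref{eq.regular} holds for some $\mu\in[2-\eps/2,2)$. Proposition~\ref{prop.exp} with this $\mu$, together with \eqref{eq.fam1}, gives \eqref{eq.exp}.
\end{proof}

\section{Convex operators}\label{sec.6}

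Theorem~\ref{thm.half} rests on the following monotonicity formula.

\begin{lem}\label{lem.mono}
Let $g$ be regular and convex, let $P$ be normalized as in \eqref{eq.pV}, and let $m(a):=\int_\R P(a,b)\,db$. Then $m(a)\asymp a\,p(a)$, and
\begin{equation}\label{eq.mono}
m'(a)=-\int_\R g_{bb}(a,b)P(a,b)\,db\le0,\qquad m\Big(\frac{V(r)}r\Big)\asymp\frac{V(r)^2}r .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq.Pest}, we have $P(z)/a+|\nabla P(z)|\le Cp(a)\,a^c|z|^{-1-c}$. Hence $m$ is $C^1$, and
\[
m(a)\le Ca\,p(a),\qquad\int_\R|\nabla P(a,b)|\,db\le Cp(a).
\]
The Harnack inequality gives $m(a)\ge ca\,p(a)$. The last claim in \eqref{eq.mono} then follows from \eqref{eq.pV}.

Integrating the divergence form \eqref{eq.L} over vertical strips, we see that the flux $\int_\R(P_a-g_bP_b)\,db$ does not depend on $a$. It is bounded by $Cp(a)$, which tends to $0$ as $a\to\infty$. So the flux is zero, and
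\[
m'(a)=\int_\R g_bP_b\,db=-\int_\R g_{bb}P\,db .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.half}]
\emph{Step 1: The estimate.} For $r\le1$ we have $V(r)/r\ge V(1)=1$. If $g$ is regular and convex, Lemma~\ref{lem.mono} therefore gives
\[
V(r)^2/r\le Cm\big(V(r)/r\big)\le Cm(1)\le C.
\]
This bound passes to the limit in Step 3 of Proposition~\ref{prop.V}. Hence $\psi_F(r)\le C\sqrt r$ for every convex $F$.

Dividing $u$ and $\varphi$ by a constant keeps the operator in the same class. So Theorem~\ref{thm.main} and Proposition~\ref{prop.basic}(a) give the $C^{1,1/2}$ estimate. Since $\psi_{F^*}(r)=r^{\alpha_F}$, we also get $\alpha_F\ge\frac12$.

\emph{Step 2: Equality.} Fix $e$, and let $g$ correspond to $(F^*)_e$. Then $V(r)=r^\alpha$ with $\alpha=\alpha_F(e)$. We claim that $\alpha=\frac12$ if and only if $g(1,\cdot)$ is affine.

If $g(1,\cdot)$ is affine, then $g$ agrees on $\{a\ge0\}$ with an admissible linear function $\ell$. The function $V$ associated with $\ell$ has $\de_1V\ge0$. So it is also a $g$-solution, and by uniqueness it is the function associated with $g$. For $\ell$, the function $m$ is constant. Thus $V(r)\asymp\sqrt r$ and $\alpha=\frac12$.

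If $g(1,\cdot)$ is not affine, then $g(1,T)+g(1,-T)-2g(1,0)=2d$ for some $T,d>0$. For large $k$ and all $a\ge1$, the convex approximations $g_k$ satisfy
\[
\int_{-Ta}^{Ta}\de_{bb}g_k\,db\ge\frac{g_k(a,Ta)+g_k(a,-Ta)-2g_k(a,0)}{Ta}\ge\frac dT .
\]
Let $P_k$, $m_k$, and $V_k$ correspond to $g_k$. On this segment, the Harnack inequality gives $P_k\ge c_Tm_k(a)/a$. So $m_k'\le-\beta m_k/a$ for $a\ge1$, with $\beta>0$ independent of $k$, and hence $m_k(a)\le Ca^{-\beta}$. Taking $a=V_k(r)/r$ and letting $k\to\infty$, we get $r^{2\alpha-1}\le Cr^{\beta(1-\alpha)}$ for $r\le1$. Thus $\alpha>\frac12$, and the claim is proved.

The asymptotic slopes of the convex function $g(1,\cdot)$ are $-g(0,-1)$ and $g(0,1)$. So it is affine if and only if $F^*(N)=F^*(-N)=0$ for some matrix
\[
N=e\otimes\be_n+\be_n\otimes e+\xi\,\be_n\otimes\be_n,\qquad\xi\in\R .
\]
This is equivalent to $F(tN)=0$ for all $t$, because $F\le F^*$ and a convex function on $\R$ that is bounded above is constant. Finally, ellipticity rules out multiples of $\be_n\otimes\be_n$ in the statement. Every other matrix allowed there is a multiple of such an $N$, for some $e$.

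\emph{Step 3: Examples.} Write $M'=(M_{1n},\dots,M_{n-1,n})$. For $\alpha\in(0,1)$, let
\begin{equation}\label{eq.example}
F(M)=\operatorname{tr}M-2\cos(\pi\alpha)\,|M'| .
\end{equation}
This operator is uniformly elliptic, since $2|N'|\le\operatorname{tr}N$ for $N\ge0$. It is convex if $\alpha\ge\frac12$, and concave otherwise. Let $\nu=\exp(i\pi\alpha)$, and define
\[
U=-\operatorname{Im}\big(\bar\nu\,\zeta^{1+\alpha}\big),\qquad\zeta=x_1+\nu|x_2|,\quad\arg\zeta\in[0,\pi].
\]
For $x_2>0$ we compute
\[
U_1=(1+\alpha)|\zeta|^\alpha\sin\big(\alpha(\pi-\arg\zeta)\big),\qquad U_2=-(1+\alpha)\operatorname{Im}\zeta^\alpha,\qquad U_{12}\ge0 .
\]
As $1-2\cos(\pi\alpha)\nu+\nu^2=0$, the function $U$ solves $\Delta U=2\cos(\pi\alpha)|U_{12}|$ for $x_2\neq0$. On the positive axis, $U>0$ and $U_2=0$. On the negative axis, $U=0$ and $U_2(x_1,0^+)<0$. Thus $U$ is a profile of every $F_e$, and $\psi_F(r)=r^\alpha$.
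\end{proof}

\section{Non-homogeneous operators}\label{sec.7}

\begin{proof}[Proof of Theorem~\ref{thm.dini}\textup{(a)}]
Fix $e$. Let $g^*$ correspond to $(F^*)_e$, and let $v=\de_1U_e$. Then $\mathcal Q_{g^*}v=\de_1f$ in $D$, where $f=\de_{22}U_e+g^*(\nabla v)$. By \eqref{eq.D2U} and \eqref{eq.psi}, in $B_1$ we have
\[
\|D^2U_e(x)\|\le s(x):=Cv(|x|)/|x|,\qquad s(x)\ge|x|^{-\eps}.
\]
Since $F_e(D^2U_e)=0$, the definition of $\omega_F$ gives
\[
|f|\le C|(F^*)_e(D^2U_e)|\le Cs\,\omega_F(1/s)\le C\omega_F(|x|^\eps)\frac{v(|x|)}{|x|}.
\]
We apply Proposition~\ref{prop.pert} to $g^*$, with $\delta(r)=C\omega_F(r^\eps)$. Its other hypotheses follow from \eqref{eq.V1} and \eqref{eq.V2}. As $v(1)=1$, it gives $C^{-1}r^{\alpha_F(e)}\le\psi_e(r)\le Cr^{\alpha_F(e)}$, with $C$ depending on $I$ but not on $e$. It remains to take the supremum in $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.dini}\textup{(b)}]
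\emph{Step 1: The operator.} Normalize $\omega(1)=1$. Let $\Omega(b)=b$ for $0\le b\le1$, and $\Omega(b)=b\,\omega(1/b)$ for $b\ge1$. This function is concave and nondecreasing, and an integration by parts gives $\int_1^\infty\Omega'(b)\frac{db}b=\infty$.

Let $\chi$ be the convolution of $\Omega'(|\cdot|)$ with a symmetric decreasing mollifier supported in $[-\frac12,\frac12]$. Then $\chi\ge0$ is smooth, even, nonincreasing on $[0,\infty)$, and equal to $1$ near $0$. Moreover,
\[
\int_0^b\chi\le2\Omega(b)\quad\text{for }b\ge1,\qquad\int_1^\infty\chi(b)\frac{db}b=\infty .
\]

Define the even function $h\ge1$ by
\[
(hh')'=1-\chi,\qquad h(0)=1,\qquad h'(0)=0.
\]
It is constant near $0$. For $b\ge0$ we have
\[
(hh')^2(b)=2\int_0^bhh'(1-\chi)\le\big(1-\chi(b)\big)h(b)^2 .
\]
Thus $|h'|\le1$ and $hh''=1-\chi-(h')^2\ge0$. For $b\ge1$ we also have $|h(b)-b|\le|h(b)^2-b^2|/b\le5\Omega(b)$. Therefore
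\[
F(M):=\operatorname{tr}M+h(|M'|)-1
\]
is convex and uniformly elliptic, with $F^*(M)=\operatorname{tr}M+|M'|$ and $\omega_F\le6\omega$. Comparing with \eqref{eq.example}, we see that $\alpha_F=\frac23$.

\emph{Step 2: The profile.} For every $e$, the operator $F_e$ corresponds to the regular function $g(a,b)=a+h(b)-1$. Let $\phi=\frac12a^2+ah(b)$, and consider the vector field
\[
J=P\,\big(a+h,\ -hh'\big)-\phi\,\big(P_a-h'P_b,\ P_b\big).
\]
It vanishes on $\de H\setminus\{0\}$. A direct computation with \eqref{eq.L} gives
\[
\dv J=\big(1-(hh')'\big)P=\chi(b)P .
\]

Near $0$ we have $h=1$, and $P-c_0a/|z|^2$ is smooth. So the flux of $J$ through $H\cap\de B_R$ tends to $\pi c_0$ as $R\downarrow0$. For $R\ge1$ the flux is at most $CR^2p(R)$, by \eqref{eq.Pest}. Hence
\begin{equation}\label{eq.flux}
\pi c_0+\int_{H\cap B_R}\chi(b)P\le CR^2p(R)\qquad\text{for }R\ge1 .
\end{equation}
In particular, $R^2p(R)$ is bounded below. By the Harnack inequality, so is $b^2P(a,b)$ on $\{1\le b\le a\le2b\}$. Since $\int_1^\infty\chi(b)\frac{db}b=\infty$, the left side of \eqref{eq.flux} diverges, and so $R^2p(R)\to\infty$ as $R\to\infty$.

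Taking $R=V(r)/r$ and using \eqref{eq.pV}, we find that $V(r)^3/r^2\to\infty$ as $r\downarrow0$. Thus the solution $U_e(x'\cdot e,x_n)$ is not in $C^{1,2/3}(B_{1/2}^+)$.
\end{proof}

\section{Non-convex operators}\label{sec.8}

The proofs of $C^{1,\alpha}$ regularity in \cite{Caf79,MS08,Fer16} use tangential semiconvexity. We replace it by a Liouville theorem for Lipschitz solutions. Step 1 below follows \cite[Proposition 2.1]{Fer16}. Step 2 uses a principle familiar from the $p$-Laplace equation: a derivative that almost attains its supremum is almost constant.

\begin{proof}[Proof of Theorem~\ref{thm.nonconvex}]
\emph{Step 1: The Lipschitz estimate.} We claim that
\begin{equation}\label{eq.lip}
\|\nabla u\|_{1/2}\le C\big(\|u\|_1+\|\varphi\|_{C^2}\big).
\end{equation}
Normalize the sum on the right to be $1$, and let $w=u-\varphi$. Then $\mathcal P^-(D^2w)\le C$ and $\mathcal P^+(D^2w^+)\ge-C$ in $B_1$. A barrier in each half-ball gives
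\begin{equation}\label{eq.below}
w\ge-C_2|x_n|\qquad\text{in }B_{7/8},
\end{equation}
with $C_2$ universal.

Let $y\in Z\cap B_{3/4}$ and $r\le\frac18$. The weak Harnack inequality for $w+C_2r$ in $B_r(y)$, followed by the local maximum principle for $w^+$ (see \cite[Theorem 4.8]{CC95}), gives $w\le Cr$ in $B_{r/4}(y)$. So $|w(x)|\le C|x-y|$ for all such $y$. The interior gradient estimate now gives \eqref{eq.lip}.

\emph{Step 2: A Liouville theorem.} Let $u$ be a globally Lipschitz solution in $\R^n$, with zero obstacle and $u(0)=0$. We claim that $u=c_1x_n-c_2|x_n|$ with $c_2\ge0$. It suffices to show that $u$ does not depend on $x'$.

Suppose that $M:=\operatorname{ess\,sup}\de_\tau u>0$ for some unit vector $\tau\perp\be_n$. For $t>0$, let $q_t=(u(\cdot+t\tau)-u)/t\le M$. If $q_t(x)>0$, then $x+t\tau\notin Z$. Hence, on $\{q_t>0\}$, the function $tq_t$ is the difference of a solution and a supersolution. By \cite[Theorem 5.3]{CC95}, $q_t^+$ is a subsolution for $\mathcal P^+$ in $\R^n$.

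We apply the weak Harnack inequality to $M-q_t^+$ and let $t\downarrow0$. For a universal $p_0>0$, and every $y\in B_R$ with $y_n\ne0$, this gives
\[
\Big(R^{-n}\int_{B_R}\big(M-(\de_\tau u)^+\big)^{p_0}\Big)^{1/p_0}\le C\big(M-(\de_\tau u(y))^+\big).
\]
So the left side tends to $0$ as $R\to\infty$. A subsequence of $u(R\,\cdot)/R$ then converges to a function $u_\infty$ with $u_\infty(0)=0$ and $\de_\tau u_\infty=M$ in $B_1$. This contradicts $u_\infty(-\tau/2)\ge0$.

\emph{Step 3: Iteration.} We claim that, for each $\eta>0$, the following holds when $R$ is large, depending only on $\eta,n,\lambda,\Lambda$. If $u$ is a solution in $B_R$, the origin is a free boundary point, and
\begin{equation}\label{eq.iter}
|\nabla u|\le1,\qquad\varphi(0)=|\nabla\varphi(0)|=0,\qquad|D^2\varphi|\le1/R,
\end{equation}
then $\|u-c_1x_n\|_1\le\eta$ for some $c_1\in\R$.

Otherwise, by Step 2, a sequence of counterexamples $(u_k,\varphi_k)$ with $R\to\infty$ converges to $c_1x_n-c_2|x_n|$ with $c_2>0$. For large $k$, Lemma~\ref{lem.pos} applies to a fixed multiple of $\varphi_k+c_1x_n-u_k$. It gives $u_k=\varphi_k$ on $B_{1/2}\cap\{x_n=0\}$, so $0$ is not a free boundary point. This proves the claim.

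Fix $\eta$ small and $R$ large. By \eqref{eq.lip} applied to $u-c_1x_n$, we have $|\nabla u-c_1\be_n|\le\frac12$ in $B_{1/2}$. Then $4R\,(u-c_1x_n)(x/(2R))$ and its obstacle satisfy \eqref{eq.iter} again.

Now let $u$ be a solution in $B_1$, normalized as in Step 1, and let $x_\circ\in B_{3/4}$ be a free boundary point. Condition \eqref{eq.iter} holds at $x_\circ$ after subtracting the tangent plane of $\varphi$ and rescaling by universal factors. Iterating, we obtain a universal $\alpha>0$ such that
\[
|\nabla u(x)-\nabla u(x_\circ)|\le C|x-x_\circ|^\alpha\qquad\text{for }x\in B_{3/4},\ x_n\ne0 .
\]
In balls that contain no free boundary point, the interior and boundary $C^{1,\alpha}$ estimates hold (\cite[Corollary 5.7]{CC95} and \cite[Theorem 1.1]{SS14}). We use them when $|x-y|$ is less than half the distance from $x$ to the free boundary, and the last display otherwise. The theorem follows, after decreasing $\alpha$ if necessary.
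\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.basic}\textup{(a)} for $n=2$]
Let $K_0=1$. By Theorem~\ref{thm.nonconvex} and a covering argument, it suffices to show that $\de_{11}u\ge-C$ in $B_{1/4}$.

Let $g$ correspond to $F$, and let $g_k$ be its regular approximations. Set $\Psi_k=\varphi(x_1)-C_2(x_2^2+k^{-2})^{1/2}$, so that $\Psi_k\le u$ by \eqref{eq.below}. We consider the penalized problem
\[
\de_{22}u_k+g_k(\nabla\de_1u_k)+\beta_k(u_k-\Psi_k)=0\quad\text{in }B_{3/4},\qquad u_k=u\quad\text{on }\de B_{3/4}.
\]
Here $\beta_k$ is smooth, convex, nonincreasing, and zero on $[0,\infty)$. We take $\beta_k(-1/k)$ so large that $\Psi_k-1/k$ is a subsolution. Perron's method gives a solution $u_k\ge\Psi_k-1/k$. It is smooth in the interior, by the planar $C^{2,\alpha}$ estimates and Schauder theory.

Let $Q=\frac Ck(1-|x|^2)$ with $C$ large. Then $u+Q$ is a supersolution of the penalized problem. Also, $u_k+Q$ is a supersolution for $F$ that lies above $u$ on $\de B_{3/4}$ and on $Z\cap B_{3/4}$. By comparison, $|u_k-u|\le C/k$.

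We differentiate the equation twice in $x_1$. The function $q=\de_{11}u_k$ satisfies
\[
\dv(A_k\nabla q)=-\beta_k'\,(q-\varphi'')-\beta_k''\,(\de_1u_k-\varphi')^2,
\]
with $A_k$ as in \eqref{eq.diff}. The right side is nonpositive where $q<-1$. So $(q+1)^-$ is a weak subsolution.

The functions $u_k$ are uniformly bounded supersolutions for a fixed Pucci operator. The one-sided $W^{2,p}$ estimate (\cite{Lin86}, \cite[Lemma 7.8]{CC95}) therefore gives $\int_{B_{1/2}}(q^-)^{p_0}\le C$ for a small universal $p_0>0$. The local maximum principle in divergence form holds for every positive exponent \cite[Theorem 4.1]{HL11}, and it yields $q\ge-C$ in $B_{1/4}$. We conclude by letting $k\to\infty$.
\end{proof}

\begin{rem}\label{rem.sharp}
The concave operators \eqref{eq.example} with $\alpha<\frac12$ show that Theorem~\ref{thm.half} fails without convexity. They also show that the exponent in Theorem~\ref{thm.nonconvex} must tend to $0$ as $\Lambda/\lambda\to\infty$.

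For $n\ge6$, estimate \eqref{eq.main} also fails without convexity. By \cite{NV13}, there is a uniformly elliptic operator $F_0$ in five variables with a nonzero solution $u_0$ that is homogeneous of degree $\frac54$. Replacing $F_0$ by a limit of $tF_0(\cdot/t)$ as $t\downarrow0$, we may assume that $F_0(0)=0$. Let
\[
F(M)=F_0\big((M_{ij})_{i,j\le5}\big)+\textstyle\sum_{i>5}M_{ii}.
\]
For each $e$, the function $g$ depends only on $a$, and so does $g_k$ if we take $\ell=a$ in \eqref{eq.gk}. The proof of Lemma~\ref{lem.mono} then shows that $m$ is constant. Thus $\psi_F(r)\asymp\sqrt r$, and the same holds for all rescalings of $F$. However, $u_0$ plus a large constant solves \eqref{eq.P} with $\varphi=0$, and it is not $C^{1,1/2}$.
\end{rem}

\end{document}
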